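\documentclass[11pt, a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{enumitem}
\usepackage[round]{natbib}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=black, urlcolor=black]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\herdisc}{herdisc}
\DeclareMathOperator{\detlb}{detlb}
\DeclareMathOperator{\opt}{opt}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Test}{\mathrm{Test}}
\newcommand{\Meas}{\mathrm{Measure}}

\title{Data-dependent factorisation for the private release of adaptive queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

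\begin{abstract}
We study the release of linear queries under differential privacy when the queries arrive one at a time and may depend on earlier answers. General interactive mechanisms have so far been shown to be nearly optimal only for worst-case workloads or for sufficiently large datasets. We give a polynomial-time mechanism that learns a factorisation of the workload on the records actually present in the data. At every dataset size, its maximum error is within a polylogarithmic factor of that of the best offline mechanism, even one that is told in advance both the workload and the support of the dataset. This settles the small-dataset problem left open by Nikolov, Tang and Ullman. It also shows that offline, online and adaptive linear queries are equally hard at every dataset size, up to polylogarithmic factors. The error bound extends to streams of insertions and deletions.
\end{abstract}

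\section{Introduction} \label{SEC: intro}

Suppose that a curator holds a dataset of at most $n$ records from a universe $\U$ of size $N$, summarised by its histogram $x\in\mathbb{Z}_{\geq 0}^{\U}$. An analyst submits functions $q_1,\ldots,q_m\colon \U\to[-1,1]$ and asks for the totals $x(q_t)=\sum_y x(y)q_t(y)$. Each query must be answered before the next one is seen, the next one may depend on all previous answers, and the whole exchange must be $(\eps,\delta)$-differentially private \citep{DMNS}. We write $Q_t$ for the $t\times N$ matrix with rows $q_1,\ldots,q_t$, and $D$ for the support of $x$.

The error that privacy forces depends strongly on the queries. If they are known in advance and the dataset is large enough, it is $\gamma_2(Q_m)/\eps$ up to logarithmic factors, where $\gamma_2$ is the factorisation norm \citep{NTZ, ENU}. \cite{NTU} matched this bound online for queries that do not depend on the answers, and \cite{NT} matched it for adaptive queries. For smaller datasets $\gamma_2(Q_m)$ can be far above the optimal error, and the problem has remained open. Take $\eps$ constant and let $h$ be the hereditary discrepancy of the workload over sets of $n$ columns. Ignoring logarithms, the known lower bound is $h$, while the mechanism of \citet[Theorem 1.3]{NTU} for adaptive counting queries has error $(nh)^{1/3}$. Those authors point out that, for the maximum error, they know of no mechanism approaching the lower bound even offline.

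In this paper we close the gap, and do so against a more demanding benchmark. Our mechanism answers an adaptive analyst with error
\begin{equation} \label{EQ: informal}
\eps^{-1}\left\{\gamma_2(Q_t[D];\lfloor\eps n\rfloor)+n^{-1}\right\}\times \mathrm{polylog}(n,m,N,1/\delta)
\end{equation}
in round $t$. Here $Q_t[D]$ retains only the columns of records that occur in the data, and $\gamma_2(\,\cdot\,;s)$ is the largest factorisation norm of a submatrix with at most $s$ rows. Apart from the logarithms and the term $n^{-1}$, the bound cannot be improved by an offline mechanism that knows $Q_t$ and $D$. Our mechanism is told neither.

The main difficulty is that a good factorisation of $Q_t[D]$ depends on $D$, which is private, and may be useless on the rest of the universe. We therefore compute the factorisation by ridge regression under public synthetic weights. These weights cannot be made to agree with $x$ to within the target error. They can, however, be made to agree with $x$ about as closely as a random subsample would, and we show that this suffices to certify each regression on the real data. A resolvent potential then bounds the average privacy cost of the records in $D$, whatever the queries do outside $D$.

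Earlier work falls largely into two groups. The first seeks mechanisms that are accurate for every workload, and includes the median mechanism \citep{RR}, private multiplicative weights \citep{HR} and iterative database constructions \citep{GRU}. These handle adaptive queries, and their best error bounds, of order $n^{1/2}$ up to logarithms, are optimal in the worst case \citep{BUV}. The second group adapts to the workload. Besides the papers above, it includes the matrix mechanism \citep{Li} and the offline mechanisms of \cite{NTZ} and \cite{Nik}, which are nearly optimal for small datasets in mean squared error. \cite{BSU} asked whether adaptive statistical queries are harder than non-adaptive online ones, and \cite{NT} showed that, for large datasets, they are harder by at most a polylogarithmic factor. We borrow several tools. The layered evaluator of \S\ref{SEC: evaluator} is due to \cite{NT}. Charging a record only for the tests that fire comes from \cite{KMS}, \cite{CL} and, in weighted form, \cite{NT}; see also \cite{FZ} on individual accounting. Our weight update is the second-order rule of \cite{CMS}, and multiplicative weights with relative error were studied by \cite{PREM}. Controlling column norms first on average and then uniformly follows the plan of \cite{NTU}. All of these ingredients are proved below in the form that we need.

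\section{Private query release} \label{SEC: target}

Two datasets are neighbours if one is obtained from the other by adding a record. An interactive mechanism is $(\eps,\delta)$-differentially private if, for every analyst, every ordered pair of neighbours $x,x'$ and every set $F$ of transcripts, $\pr_x(F)\leq e^{\eps}\pr_{x'}(F)+\delta$. Our accuracy statements allow the analyst to know $x$ and to see all the past internal variables of the mechanism. We assume that $n$ and $m$ are public, that $0<\eps\leq 1$, and that $s=\lfloor \eps n\rfloor\geq 1$. If $\eps n<1$, answering zero already achieves \eqref{EQ: informal}.

For weights $w\geq 0$ and functions $f,g$ on $\U$, write $w(f)=\sum_y w(y)f(y)$, $\langle f,g\rangle_w=w(fg)$ and $\Vert f\Vert_w^2=w(f^2)$. Norms and inner products without a subscript are Euclidean, $1_A$ is the indicator of $A$, and $C$ denotes a positive absolute constant that may change between occurrences.

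The factorisation norm $\gamma_2(B)$ of a matrix $B$ is the least $\Gamma$ for which $B$ is the product of a matrix with rows of norm at most $\Gamma$ and a matrix with columns of norm at most one. We set
\begin{equation*}
\gamma_2(B;s)=\max\{\gamma_2(B')\colon B' \text{ consists of at most } s \text{ rows of } B\}.
\end{equation*}
This is at least the largest absolute entry of $B$, and $\gamma_2(Q_t)\leq t^{1/2}$.

Two published results relate these quantities to discrepancy. Let $\detlb(B)$ be the maximum of $\vert\det B'\vert^{1/k}$ over all $k$ and all $k\times k$ submatrices $B'$. Let $\herdisc(B)$ be the maximum, over column submatrices $B'$, of $\min\Vert B'\chi\Vert_\infty$, where $\chi$ ranges over vectors of signs. For a non-zero matrix $B$,
\begin{equation} \label{EQ: disc}
\gamma_2(B)\leq C\log\{2\,\mathrm{rank}(B)\}\detlb(B),\qquad \detlb(B)\leq 2\herdisc(B),
\end{equation}
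by \cite{MNT} and \cite{LSV} respectively. Hence $\gamma_2(B;s)$ is at most $C\log(2s)$ times the hereditary discrepancy over sets of at most $s$ columns. We use \eqref{EQ: disc} only for the lower bound and the examples.

Finally, we define the benchmark. For a workload $Q$ and a set $D\subseteq\U$, consider $(\eps,\delta)$-differentially private mechanisms defined only on datasets of size at most $n$ with support contained in $D$. Let $\opt(Q,D)$ be the infimum of those $a$ for which one such mechanism, on each of these datasets, answers all of $Q$ to within $a$ with probability at least $9/10$. The mechanism may be designed for $Q$ and $D$. The usual offline optimum is $\opt(Q,\U)$, which is at least as large.

\section{The mechanism} \label{SEC: mechanism}

\subsection{Access to the data}

Let $\beta,\delta\in(0,1/2]$, where $\beta$ is the permitted probability of failure. For a sufficiently large absolute constant $C_0$, put
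\begin{equation*}
L=\left\lceil C_0\log\frac{nmN}{\beta\delta}\right\rceil,\qquad \sigma=\frac{8L^{5/2}}{\eps},\qquad \tau=\sigma L,\qquad \mu_0=1536\,\tau L.
\end{equation*}
The mechanism touches the data only through two randomised calls. The call $\Meas(f)$ returns $x(f)$ plus $N(0,\sigma^2)$ noise. The call $\Test(f,z)$ returns one, in which case we say that it fires, with probability $[1+\exp\{-(x(f)-z)/\sigma\}]^{-1}$, and returns zero otherwise. A measurement, or a test that fires, charges $f(y)^2$ to each $y\in\U$. A test that does not fire charges nothing. Everything else is computed from the queries and the results of these calls.

We call a measurement accurate if its error is at most $\tau$. We call a test accurate if it fires and $x(f)\geq z-\tau$, or does not fire and $x(f)\leq z+\tau$. Given the past, each call is inaccurate with probability at most $e^{-L}$. Let $\G$ be the event that all calls are accurate.

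\subsection{The layered evaluator} \label{SEC: evaluator}

The following procedure of \cite{NT} estimates adaptively chosen linear combinations of a growing list of registered functions $h_1,\ldots,h_d$. It keeps an estimate $\hat\theta$ of $\theta=(x(h_1),\ldots,x(h_d))$ and an orthogonal decomposition $\mathbb{R}^d=V_0\oplus\cdots\oplus V_L$. When a new function $h_d$ is registered, all stored vectors are padded with a zero, the new coordinate direction is added to $V_0$, and $\hat\theta_d$ is set to $\Meas(h_d)$.

Given a request $\ell\in\mathbb{R}^d$, the evaluator visits $i=0,\ldots,L-1$ in order, skipping $i$ if $\ell$ is orthogonal to the current $V_i$. Let $v$ be the normalised projection of $\ell$ onto $V_i$ and let $f=\sum_a v_ah_a$. The evaluator calls $\Test(f,\langle v,\hat\theta\rangle+3\tau)$ and $\Test(-f,-\langle v,\hat\theta\rangle+3\tau)$. If either fires, it moves the direction $v$ from $V_i$ to $V_{i+1}$ and resets the component of $\hat\theta$ along $v$ to $\Meas(f)$. After the last layer it returns $\langle\ell,\hat\theta\rangle$.

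\subsection{Pools} \label{SEC: pools}

Let $J=\lfloor\log_2 n\rfloor+1$. The universe is distributed among pools $j=0,\ldots,LJ-1$, and pool $j$ has tolerance $\alpha_j=2^{\lfloor j/J\rfloor}/n$. At the start all of $\U$ is admitted to pool $0$. An element that leaves a pool is admitted to the next one, or is discarded if there is none. We now describe one pool, omitting the index $j$.

The pool keeps the set $H$ of elements admitted so far, the set $A\subseteq H$ of those that have not left, and a list of the others in order of departure. It has synthetic weights $w$, initially $1/N$ on all of $\U$, and counters $\kappa$, initially zero. It also has an initially empty list of functions $r_1,\ldots,r_M$, called rows, and its own evaluator. We write $r(y)=(r_1(y),\ldots,r_M(y))$.

To \emph{check} a function $\phi$, the pool calls
\begin{equation*}
\Test\{\zeta\phi-2\phi^2,\; w(\zeta\phi)+2\tau\}
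\end{equation*}
for $\zeta=1$ and then for $\zeta=-1$. As soon as one of these fires, it makes a \emph{correction}: it replaces $w$ by $w(1+\zeta\phi)$ and $\kappa$ by $\kappa+\phi^2$, pointwise, and returns to Step 1 below. If neither fires, $\phi$ passes the check.

On receiving a query $q$, the pool makes passes through the following steps until it produces an output.
\begin{enumerate}[label=Step \arabic*., leftmargin=*]
\item Every $y\in A$ with $\vert q(y)\vert>\alpha$, or $\Vert r(y)\Vert^2>1/2$, or $\kappa(y)>4L$, leaves the pool. For each dyadic block $I$ of positions in the departure list that has just been filled, register $r_11_I,\ldots,r_M1_I$ with the evaluator, identifying $I$ with the elements that it holds.
\item For each scale $\mu\in\{\mu_0,2\mu_0,4\mu_0,\ldots\}$, define
\begin{equation*}
c_\mu=\arg\min_{c\in\mathbb{R}^M}\left[\Vert\{q-\langle c,r\rangle\}1_A\Vert_w^2+\mu\Vert c\Vert^2\right],\qquad u_\mu=\{q-\langle c_\mu,r\rangle\}1_A.
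\end{equation*}
The scale is \emph{violated} if $\Vert u_\mu\Vert_w^2>\mu\alpha^2$. Let $\mu$ be the largest violated scale, or $\mu_0$ if there is none, and write $c=c_\mu$, $u=u_\mu$.
\item Check $u^2/(64L\alpha^2)$.
\item If no scale is violated, check $u/(4\alpha L^{1/2})$. Then output $w(u)$ plus the evaluator's estimate of $x(\langle c,r\rangle 1_A)$, and stop.
\item Otherwise choose at most $2M$ vectors $\omega_i\in\mathbb{R}^M$ such that
\begin{equation} \label{EQ: flat}
\max_i\vert\langle\omega_i,g\rangle\vert\geq\Vert g\Vert\quad(g\in\mathbb{R}^M),\qquad \max_{i,y}\vert\langle\omega_i,r(y)\rangle\vert\leq L^{1/2},
\end{equation}
with no vectors needed if $M=0$. Check each function $u\langle\omega_i,r\rangle/(24L\alpha)$. Then append the row $r_{M+1}=u/\{\alpha(8L)^{1/2}\}$, register it, and return to Step 1.
\end{enumerate}

The request in Step 4 is formed as follows. The departure list is a disjoint union of at most $\log_2N+1$ filled dyadic blocks $I$. All rows vanish outside $H$, so
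\begin{equation} \label{EQ: request}
\langle c,r\rangle 1_A=\sum_a c_ar_a-\sum_I\sum_a c_ar_a1_I.
\end{equation}
A row appended after $I$ was filled vanishes on $I$, and its term is omitted. Thus \eqref{EQ: request} is a combination of registered functions whose coefficient vector has norm at most $L^{1/2}\Vert c\Vert$.

In round $t$ the pools process $q_t$ in increasing order. Each pool also has a flag, initially lowered. After producing its output, a pool with a lowered flag calls $\Test(1_H,2\tau)$, and raises the flag permanently if the test fires. The answer $a_t$ is the sum of the outputs of the pools whose flags are raised.

The mechanism halts, and answers zero from then on, as soon as some pool has $w(1_\U)>4nL$, more than $n$ rows, or more than $n$ corrections. We shall see that this does not happen on $\G$.

\section{Theoretical analysis}

\subsection{Privacy}

Privacy rests on bounds that hold whether or not the calls are accurate. The following lemma collects them and shows that the steps are well defined. All proofs are in the Appendix.

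\begin{lemma} \label{LEM: ridge}
On every run, in every pass of every pool, no scale $\mu\geq 4nL$ is violated, and
\begin{equation*}
\Vert u\Vert_w^2\leq 2\mu\alpha^2,\qquad \Vert c\Vert\leq\alpha L^{1/2},\qquad \Vert u\Vert_\infty\leq 2\alpha L^{1/2}.
\end{equation*}
Furthermore, $\Vert r(y)\Vert\leq 1$ for all $y$ at all times, vectors satisfying \eqref{EQ: flat} can be found in polynomial time, and every function checked has $\Vert\phi\Vert_\infty\leq 1/2$.
\end{lemma}

An element leaves a pool before its charges there become large, so its total charge is bounded regardless of the queries.

\begin{proposition} \label{PROP: privacy}
The mechanism is $(\eps,\delta)$-differentially private, it uses a number of arithmetic operations polynomial in $n$, $m$, $N$ and $L$, and $\pr(\G)\geq 1-\beta$.
\end{proposition}

The rest of the analysis is deterministic and takes place on $\G$. In particular, it is unaffected by how the queries were chosen.

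\begin{proposition} \label{PROP: evaluator}
On $\G$, each evaluator answers every request $\ell$ with error at most $4\tau L^{1/2}\Vert\ell\Vert$.
\end{proposition}

\subsection{Synthetic weights as a subsample}

Fix a round $t$, and let $n_j$ be the number of records, counted with multiplicity, admitted to pool $j$ by the end of that round. The next two propositions concern pool $j$ up to that time, or up to and including the step at which the mechanism halts if that is earlier.

\begin{proposition} \label{PROP: weights}
On $\G$, every $\phi$ that passes its check satisfies
\begin{equation} \label{EQ: pass}
\vert x(\phi)-w(\phi)\vert\leq 3\tau+2x(\phi^2).
\end{equation}
Moreover, $x(\kappa)\leq n_jL$, $w(1_\U)\leq 4nL$, and the pool makes at most $n$ corrections.
\end{proposition}

Applying \eqref{EQ: pass} to a suitable multiple of $f$ gives an error of order $\tau^{1/2}\Vert f\Vert_x+\tau\Vert f\Vert_\infty$. This is the error that Bernstein's inequality gives for a reweighted subsample retaining each record with probability $1/\tau$. For a typical counting query it is of order $(\tau n)^{1/2}$, so the weights cannot answer the query itself. They can answer a residual of small norm, as in Step 4, and they can guide a regression whose ridge penalty is at least $\mu_0$.

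\subsection{The cost of the factorisation}

Step 5 verifies that the normal equations, which hold exactly under $w$, hold approximately under $x$. The appended row is then well aligned with the residual that one would compute from the real data. This leads to the central estimate of the paper.

\begin{proposition} \label{PROP: rows}
On $\G$ the following hold.
\begin{enumerate}[label=(\roman*)]
\item The output for each query $q$ differs from $x(q1_A)$ by at most $C\tau L^{3/2}\alpha$.
\item The pool has at most $s$ rows.
\item If $\Gamma>0$ and $\Gamma\geq\gamma_2(Q_t[D];s)$, then
\begin{equation*}
\sum_y x(y)\Vert r(y)\Vert^2\leq 16L\,n_j\,\Gamma^2/\alpha^2.
\end{equation*}
\end{enumerate}
\end{proposition}

Part (ii) explains why only $s$ rows of the workload matter. Part (iii) involves no column outside $D$: such columns may make the regression under $w$ misleading, but a misleading regression provokes a correction before any row is appended. Once $\alpha\geq 12L^{1/2}\Gamma$, Propositions \ref{PROP: weights} and \ref{PROP: rows} imply that at most half of the records admitted to a pool ever leave it.

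\section{Near-optimality at every dataset size} \label{SEC: main}

We can now state the main result. The mechanism needs no prior bound on the factorisation norm, and the guarantee in round $t$ refers only to the queries asked so far.

\begin{theorem} \label{TH: main}
The mechanism of \S\ref{SEC: mechanism} is $(\eps,\delta)$-differentially private and runs in polynomial time. For every dataset $x$ of size at most $n$ with support $D$, and every adaptive analyst, with probability at least $1-\beta$,
\begin{equation} \label{EQ: main}
\vert a_t-x(q_t)\vert\leq\frac{CL^{13/2}}{\eps}\left\{\gamma_2(Q_t[D];\lfloor\eps n\rfloor)+\frac1n\right\}\qquad(t=1,\ldots,m).
\end{equation}
\end{theorem}

For counting queries the term $1/n$ can be dropped unless $Q_t[D]=0$, since the first term is otherwise at least one. The matching lower bound follows from the reconstruction argument of \cite{DN} and \cite{MN}.

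\begin{proposition} \label{PROP: lower}
If $\delta\leq\eps/100$, then for every $Q$ and $D$,
\begin{equation*}
\gamma_2(Q[D];s)\leq C\eps\log^2(2s)\opt(Q,D).
\end{equation*}
\end{proposition}

Substituting this in \eqref{EQ: main} gives the competitive form of the result.

\begin{corollary} \label{COR: competitive}
If $\delta\leq\eps/100$, then with probability at least $1-\beta$, for all $t\leq m$,
\begin{equation*}
\vert a_t-x(q_t)\vert\leq CL^{17/2}\opt(Q_t,D)+CL^{13/2}/(\eps n).
\end{equation*}
\end{corollary}

Take any family of queries, and suppose that every set of $m$ of them can be answered offline with error $a$ on datasets of size at most $n$. Since $\opt(Q_t,D)\leq\opt(Q_t,\U)$, any $m$ adaptively chosen members of the family can then be answered with error $CL^{17/2}\{a+1/(\eps n)\}$. This answers the question of \cite{BSU} at every dataset size, up to powers of $L$. It gives no information when the universe is exponentially large in $m$, a regime in which they separate the offline and online models.

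Because pools accept new elements at any time, the method also applies under continual observation. Consider a fixed stream of at most $n$ insertions and deletions spread over the $m$ rounds, with neighbouring streams differing by one update. Let $x_t$ be the signed histogram after the updates of round $t$, and $D_t$ the set of elements updated so far.

\begin{corollary} \label{COR: stream}
There is a polynomial-time $(\eps,\delta)$-differentially private mechanism that sees the updates only as they arrive and satisfies \eqref{EQ: main} against every adaptive analyst, with probability at least $1-\beta$, when $x$ and $D$ are replaced by $x_t$ and $D_t$.
\end{corollary}

\section{Examples} \label{SEC: examples}

We illustrate Theorem \ref{TH: main} for counting queries, omitting powers of $L$. Since $\gamma_2(Q_t[D];s)\leq s^{1/2}$, the error never exceeds $(n/\eps)^{1/2}$, the rate of private multiplicative weights. By \eqref{EQ: disc}, it is also at most $h/\eps$, where $h\geq1$ bounds the hereditary discrepancy over sets of $s$ columns. For constant $\eps$ and $h$ polylogarithmic, this replaces the $n^{1/3}$ of \cite{NTU} by a polylogarithmic error.

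The restriction to $D$ gives further gains. The error is at most $k^{1/2}/\eps$ if each record in the data satisfies at most $k$ queries, or if each query is satisfied by at most $k$ distinct records in the data; in both cases one factor can be taken to be the identity. The same bound holds if $Q_t[D]$ has rank at most $k$ \citep{LMSS}. None of these conditions has to be known, or to hold elsewhere in the universe. The bound is also stable under contamination, because $b$ additional arbitrary records increase the factorisation norm by at most $b^{1/2}$.

As a geometric example, let $\U$ be a finite subset of a Euclidean space and let the queries count records in halfspaces. When the ambient dimension is large, $Q_m$ can be any binary matrix, and the bound of \cite{NT} can be polynomial in $m$ and $N$. Suppose that the data lie in an unknown affine subspace of fixed dimension $k$. Halfspaces have discrepancy $O(s^{1/2-1/(2k)})$ on any $s$ points of that subspace \citep{Mat}, so our error is at most $(\eps n)^{1/2-1/(2k)}/\eps$. For data on an unknown line it is polylogarithmic, divided by $\eps$.

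\section{Discussion}

Up to polylogarithmic factors, a private curator gains nothing from being told the queries in advance, or from being told which elements of the universe occur in the data. This holds at every dataset size. The benchmark is a worst case over datasets with a given support, so it leaves room for further gains from special multiplicities.

We have not optimised the power of $L$. On large datasets with full support, the earlier factorisation mechanisms may well be more accurate. Some logarithmic loss relative to $\gamma_2$ is necessary for any online mechanism \citep{NT}, and the best exponent is unknown. Like private multiplicative weights, our mechanism stores a weight for each element of the universe, and we have counted operations in exact real arithmetic. It would be useful to identify classes of queries for which the regressions and corrections can be carried out without enumerating $\U$.

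\newpage
\section*{Appendix}

\subsection*{Proof of Lemma \ref{LEM: ridge}}

We use induction over passes, assuming that $\Vert r(y)\Vert\leq1$ for all $y$ at the start of the pass. The weights are positive, because all earlier checked functions were bounded by $1/2$. By the halting rule, $M\leq n$ and $w(1_\U)\leq 4nL$.

Work with functions on $A$ and the inner product $\langle\cdot,\cdot\rangle_w$, and let $Sf=\sum_a\langle r_a,f\rangle_wr_a$. The usual ridge formulae give $u_\mu=\mu(S+\mu)^{-1}q$ and
\begin{equation*}
F(\mu):=\Vert c_\mu\Vert^2+\mu^{-1}\Vert u_\mu\Vert_w^2=\langle q,(S+\mu)^{-1}q\rangle_w.
\end{equation*}
Put $e(\mu)=\mu^{-1}\Vert u_\mu\Vert_w^2$. If $S$ has eigenvalues $\lambda_i\geq0$ and $q$ has coordinates $z_i$ in an orthonormal eigenbasis, then $e(\mu)=\sum_i\mu z_i^2/(\lambda_i+\mu)^2$ and $F(\mu)=\sum_iz_i^2/(\lambda_i+\mu)$. Comparing terms gives
\begin{equation*}
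e(\mu)\leq 2e(2\mu),\qquad F(\mu)-F(2\mu)\leq e(\mu),\qquad e(\mu)\leq F(\mu)\leq\mu^{-1}\Vert q1_A\Vert_w^2\leq 4nL\alpha^2/\mu,
\end{equation*}
where the last inequality uses $\vert q\vert\leq\alpha$ on $A$. Hence $e(\mu)\leq F(\mu)\leq\alpha^2$ for $\mu\geq4nL$, and no such scale is violated.

Now let $\mu$ be the scale chosen in Step 2. Every larger scale has $e\leq\alpha^2$, so $e(\mu)\leq2\alpha^2$. There are at most $L-2$ scales below $4nL$. Telescoping up to the first scale that is at least $4nL$ gives $\Vert c\Vert^2\leq F(\mu)\leq L\alpha^2$. Therefore $\Vert u\Vert_\infty\leq\alpha+\alpha L^{1/2}\leq2\alpha L^{1/2}$. An appended row has square at most $1/2$ and is supported on $A$, where $\Vert r(y)\Vert^2\leq1/2$ by Step 1. This completes the induction for the column norms.

For \eqref{EQ: flat} we use a randomised Hadamard matrix, as in \cite{AC}. Take the first $M$ columns of a Hadamard matrix whose order $M'$ is the least power of two with $M'\geq M$. Multiply the columns by independent uniform signs, and let $\omega_1,\ldots,\omega_{M'}$ be the rows of the result. Then $\sum_i\langle\omega_i,g\rangle^2=M'\Vert g\Vert^2$, which gives the first condition. Also,
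\begin{equation*}
E\sum_{i,y}\cosh\{L^{1/2}\langle\omega_i,r(y)\rangle\}\leq 2nNe^{L/2}<e^L/2.
\end{equation*}
The method of conditional expectations finds signs for which the sum is below $e^L/2$, and these satisfy the second condition. Finally, the functions checked in Steps 3, 4 and 5 are bounded by $1/16$, $1/2$ and $1/12$ respectively. \qed

\subsection*{Proof of Proposition \ref{PROP: privacy}}

We first bound the charges on an arbitrary run. Fix a pool and $y\in\U$. The element lies in at most $\log_2N+1$ dyadic blocks, so by Lemma \ref{LEM: ridge} the registered functions satisfy $\sum_ah_a(y)^2\leq L$. Their initial measurements charge at most $L$.

A direction that leaves $V_i$ remains in $V_{i+1}\oplus\cdots\oplus V_L$ forever, so the directions leaving $V_i$ are orthonormal. By Bessel's inequality, the corresponding values $f(y)^2$ sum to at most $L$. Each such direction is charged at most three times. The evaluator therefore charges at most $(3L+1)L$, and all the functions it uses are bounded by $L^{1/2}$.

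A correction charges $\{\zeta\phi(y)-2\phi(y)^2\}^2\leq4\phi(y)^2$. Checked functions vanish outside $A$, so Step 1 ensures that $\kappa(y)\leq4L+1/4$. The corrections thus charge at most $16L+1$, and the flag charges at most one. The pool charges at most $4L^2$ in all. There are at most $L^2$ pools, so the total charge to $y$ is at most $4L^4$. Every function passed to a call is bounded by $L^{1/2}$.

Let $x'$ differ from $x$ by one copy of $y$, fix the analyst's coins, and put $\lambda=2L/\eps$. Consider a call with function $f$, conditionally on the earlier results, and let $\rho$ be the likelihood ratio of its result under $x$ against $x'$. Write $\Delta=\{x'(f)-x(f)\}/\sigma$ and $a=\lambda\Delta$, so that $\vert a\vert\leq1/4$. For a measurement,
\begin{equation*}
E_x(\rho^\lambda)=\exp\{\lambda(\lambda+1)\Delta^2/2\}\leq e^{4a^2}.
\end{equation*}
For a test with result $b\in\{0,1\}$ that fires with probability $p$ under $x$, we have $\rho=e^{-\Delta b}\{1+p(e^\Delta-1)\}$. Hence
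\begin{align*}
E_x(\rho^\lambda e^{-4a^2b})&=\{1+p(e^\Delta-1)\}^\lambda\{1+p(e^{-a-4a^2}-1)\}\\
&\leq\exp\left[p\{\lambda(e^\Delta-1)+e^{-a-4a^2}-1\}\right].
\end{align*}
Using $e^z\leq1+z+3z^2/4$ for $\vert z\vert\leq1$, together with $\vert a+4a^2\vert\leq2\vert a\vert$, the expression in braces is at most $a+3a^2/4-a-4a^2+3a^2\leq0$.

It follows that the running product of the $\rho^\lambda$, multiplied by $\exp(-4\lambda^2/\sigma^2\times\text{charge to }y\text{ so far})$, is a supermartingale under $x$. The likelihood ratio $R$ of the full sequence of results therefore has $E_x(R^\lambda)\leq\exp(16\lambda^2L^4/\sigma^2)=e^L$. By Markov's inequality, $\pr_x(R>e^\eps)\leq e^{L-\lambda\eps}=e^{-L}\leq\delta$. This gives $(\eps,\delta)$-differential privacy, since the transcript is a function of the results.

Each pass ends with an output, a correction or a new row, so a pool makes at most $m+2n+2$ passes. A pass makes $O(n)$ checks and needs at most $L$ ridge regressions. A pool registers at most $(n+1)(2N+1)$ functions, and each request uses at most $3L$ calls. The number of operations is therefore polynomial, and the number of calls is at most $CL^2\{(m+n)n+nN+mL\}$. For $C_0$ large this is at most $\beta e^L$, and a union bound gives $\pr(\G)\geq1-\beta$. \qed

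\subsection*{Proof of Proposition \ref{PROP: evaluator}}

Let $\eta=\hat\theta-\theta$ and let $P_i$ be the projection onto the current $V_i$. On $\G$, a direction $v$ that leaves $V_i$ has $\vert\langle v,\eta\rangle\vert\geq2\tau$, so its departure lowers $\Vert P_i\eta\Vert^2$ by at least $4\tau^2$. A direction entering $V_i$ is freshly measured, and raises $\Vert P_i\eta\Vert^2$ by at most $\tau^2$. Nothing else changes this quantity. Thus at most a quarter as many directions leave $V_i$ as enter it. Fewer than $4^L$ functions are registered, so $V_L$ remains trivial.

After layer $i$ has been visited, either $P_i\ell=0$, or neither test fired and $\vert\langle P_i\ell,\eta\rangle\vert\leq4\tau\Vert P_i\ell\Vert$. Visits to later layers change neither $V_i$ nor $P_i\eta$. The final error is therefore at most $4\tau\sum_{i<L}\Vert P_i\ell\Vert\leq4\tau L^{1/2}\Vert\ell\Vert$. \qed

\subsection*{Proof of Proposition \ref{PROP: weights}}

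If neither test fires, then $x(\zeta\phi)-2x(\phi^2)\leq w(\zeta\phi)+3\tau$ for both signs, which is \eqref{EQ: pass}.

Let $\tilde x$ be the restriction of $x$ to the elements admitted to the pool by the end of round $t$, so that its total mass is $n_j$. Every checked function is supported on these elements. Define
\begin{equation*}
\Phi=\sum_y\left\{\tilde x(y)\log\frac{\tilde x(y)}{w(y)}-\tilde x(y)+w(y)\right\}\geq0.
\end{equation*}
A correction occurs only if $x(\zeta\phi)-2x(\phi^2)\geq w(\zeta\phi)+\tau$. Since $\log(1+z)\geq z-z^2$ for $\vert z\vert\leq1/2$, it changes $\Phi$ by
\begin{equation*}
-x\{\log(1+\zeta\phi)\}+w(\zeta\phi)\leq-x(\zeta\phi)+x(\phi^2)+w(\zeta\phi)\leq-\tau-x(\phi^2).
\end{equation*}
If $n_j=0$, then initially $\Phi=1<\tau$, so there are no corrections and the claims hold. Otherwise, initially $\Phi\leq n_j\log(nN)\leq n_jL$. Summing over corrections shows that $x(\kappa)\leq n_jL$, and that there are at most $n_jL/\tau\leq n$ of them. Finally, $a\log(a/b)-a+b\geq b/2-a\log2$ for $a\geq0$ and $b>0$, so $w(1_\U)\leq2\Phi+2n\log2\leq4nL$. \qed

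\subsection*{Proof of Proposition \ref{PROP: rows}}

Consider a pass that ends with an output or a new row. All its checks were passed with the same weights $w$. Applying \eqref{EQ: pass} in Step 3, and using $u^2\leq4L\alpha^2$, we obtain
\begin{equation*}
\left\vert\Vert u\Vert_x^2-\Vert u\Vert_w^2\right\vert\leq192\tau L\alpha^2+\frac{x(u^4)}{32L\alpha^2}\leq\frac{\mu\alpha^2}{8}+\frac{\Vert u\Vert_x^2}{8}.
\end{equation*}
By Lemma \ref{LEM: ridge} and the definition of a violated scale, it follows that
\begin{equation} \label{EQ: norms}
\Vert u\Vert_x^2\leq3\mu\alpha^2,\qquad\text{and}\qquad\Vert u\Vert_x^2\geq\mu\alpha^2/2\ \text{ if $\mu$ is violated}.
\end{equation}

(i) In Step 4 we have $\mu=\mu_0$. By \eqref{EQ: pass} and \eqref{EQ: norms},
\begin{equation*}
\vert x(u)-w(u)\vert\leq12\tau\alpha L^{1/2}+\frac{\Vert u\Vert_x^2}{2\alpha L^{1/2}}\leq C\tau\alpha L^{1/2}.
\end{equation*}
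The request \eqref{EQ: request} has norm at most $\alpha L$, so by Proposition \ref{PROP: evaluator} it is answered to within $4\tau L^{3/2}\alpha$. The claim follows from $q1_A=u+\langle c,r\rangle1_A$.

(ii) By \eqref{EQ: norms}, every row has $\Vert r_a\Vert_x^2\geq\mu_0/(16L)=96\tau\geq1/\eps$. On the other hand, $\sum_a\Vert r_a\Vert_x^2=\sum_yx(y)\Vert r(y)\Vert^2\leq n$. Hence $M\leq\lfloor\eps n\rfloor=s$.

(iii) We first study a single pass in which a row is appended, at scale $\mu$. Define $g\in\mathbb{R}^M$ by $g_a=\langle u,r_a\rangle_x-\langle u,r_a\rangle_w$. The checks in Step 5, with \eqref{EQ: flat} and \eqref{EQ: norms}, give
\begin{equation} \label{EQ: gradient}
\Vert g\Vert\leq\max_i\vert\langle\omega_i,g\rangle\vert\leq72\tau L\alpha+\frac{2L\Vert u\Vert_x^2}{24L\alpha}\leq\frac{\mu\alpha}{2}.
\end{equation}

Now work with functions on $A\cap D$ and the inner product $\langle\cdot,\cdot\rangle_x$. Let $Tv=\sum_av_ar_a$ for $v\in\mathbb{R}^M$, let $T^*$ be the adjoint of $T$, and put $K=(TT^*+\mu)^{-1}$. The ridge residual of $q$ on the real data is $z=\mu Kq$. The normal equations under $w$ say that $\langle u,r_a\rangle_w=\mu c_a$, so $T^*u=\mu c+g$. Since $Tc=q-u$, we get $(TT^*+\mu)u=\mu q+Tg$, that is, $u-z=KTg$. The singular values of $KT$ have the form $\nu/(\nu^2+\mu)\leq1/(2\mu^{1/2})$. By \eqref{EQ: norms} and \eqref{EQ: gradient},
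\begin{equation*}
\Vert u-z\Vert_x\leq\mu^{1/2}\alpha/4\leq\Vert u\Vert_x/2,
\end{equation*}
and hence $\langle z,u\rangle_x\geq\Vert u\Vert_x^2/2$. The new row $f=r_{M+1}$ is a positive multiple of $u$, so
\begin{equation} \label{EQ: aligned}
\langle z,f\rangle_x^2\geq\Vert u\Vert_x^2\Vert f\Vert_x^2/4\geq\mu\alpha^2\Vert f\Vert_x^2/8.
\end{equation}

By (ii), at most $s$ of the queries $q_1,\ldots,q_t$ cause a row to be appended in this pool. There are therefore functions $p_1,\ldots,p_k$ on $D$, with $\sum_ip_i(y)^2\leq1$ for every $y\in D$, such that each of those queries equals $\sum_i\ell_ip_i$ on $D$ for some $\ell$ with $\Vert\ell\Vert\leq\Gamma$. These functions depend on the realised run and are used only in the analysis. For each scale $\mu$, define
\begin{equation*}
\Psi_\mu=\sum_{i=1}^k\min_{v\in\mathbb{R}^M}\left[\sum_{y\in A\cap D}x(y)\{p_i(y)-\langle v,r(y)\rangle\}^2+\mu\Vert v\Vert^2\right]=\mu\sum_{i=1}^k\langle p_i,Kp_i\rangle_x.
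\end{equation*}
This potential is non-negative and does not depend on $w$. It cannot increase when an element leaves or a row is appended. A newly admitted element $y$ has $r(y)=0$, so it raises $\Psi_\mu$ by at most $x(y)$. Regarding the pool as initially empty, we conclude that the total decrease of $\Psi_\mu$ is at most $n_j$.

When the row $f$ is appended at scale $\mu$, the Sherman--Morrison formula shows that $\Psi_\mu$ falls by
\begin{equation*}
\frac{\mu\sum_i\langle p_i,Kf\rangle_x^2}{1+\langle f,Kf\rangle_x}\;\geq\;\frac{\mu\langle q,Kf\rangle_x^2}{2\Gamma^2}\;=\;\frac{\langle z,f\rangle_x^2}{2\mu\Gamma^2}\;\geq\;\frac{\alpha^2\Vert f\Vert_x^2}{16\Gamma^2}.
\end{equation*}
The first inequality uses the Cauchy--Schwarz inequality and $\langle f,Kf\rangle_x\leq\Vert f\Vert_x^2/\mu\leq3/(8L)\leq1$. The last is \eqref{EQ: aligned}. Thus the rows appended at any one scale satisfy $\sum\Vert r_a\Vert_x^2\leq16n_j\Gamma^2/\alpha^2$. By Lemma \ref{LEM: ridge}, rows are appended at no more than $L$ scales, and summing over these proves (iii). \qed

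\subsection*{Proof of Theorem \ref{TH: main}}

Privacy and running time are given by Proposition \ref{PROP: privacy}. Assume that $\G$ holds. By Propositions \ref{PROP: weights} and \ref{PROP: rows}(ii), none of the halting conditions is ever met.

Fix $t$ and put $\Gamma=\gamma_2(Q_t[D];s)+1/n$. Let $n_{LJ}$ be the number of records discarded by the end of round $t$, so that $n\geq n_0\geq n_1\geq\cdots\geq n_{LJ}$. Let $i$ be the least non-negative integer with $2^i/n\geq12L^{1/2}\Gamma$. As $1/n\leq\Gamma\leq m^{1/2}+1$, we have $2^i/n\leq24L^{1/2}\Gamma$ and $i+1\leq L$.

Consider a pool $j\geq iJ$, so that $\alpha_j\geq12L^{1/2}\Gamma$. No record leaves it on account of $\vert q(y)\vert>\alpha_j$, since the first $t$ queries are bounded by $\Gamma$ on $D$. By Proposition \ref{PROP: weights} and Markov's inequality, at most $n_j/4$ records have $\kappa(y)>4L$. By Proposition \ref{PROP: rows}(iii), $\sum_yx(y)\Vert r(y)\Vert^2\leq n_j/9$, so at most $2n_j/9$ records have $\Vert r(y)\Vert^2>1/2$. Hence $n_{j+1}\leq n_j/2$. Since $2^J>n$, it follows that $n_j=0$ for all $j\geq(i+1)J$. In particular no record has been discarded, and
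\begin{equation*}
x(q_t)=\sum_jx(q_t1_{A_j}),
\end{equation*}
where $A_j$ is the set $A$ of pool $j$ at the time of its output in round $t$.

A pool with a raised flag has $n_j\geq\tau>0$, and so $j<(i+1)J$. The tolerances of these pools sum to at most $J2^{i+1}/n\leq48L^{3/2}\Gamma$. By Proposition \ref{PROP: rows}(i), their outputs have total error at most $C\tau L^3\Gamma$.

If some flag is lowered at the end of the round, let $j^*$ be the first such pool. Its test did not fire in round $t$, so $n_{j^*}\leq3\tau$. Every record in a pool with a lowered flag was admitted to pool $j^*$, so omitting all these pools adds at most $3\tau\Gamma$ to the error. Since $\tau=8L^{7/2}/\eps$, we obtain \eqref{EQ: main}. The argument applies to every $t$ on the same event $\G$. \qed

\subsection*{Proof of Proposition \ref{PROP: lower}}

We may assume that $Q[D]\neq0$. By \eqref{EQ: disc}, $Q[D]$ has a square submatrix $B$ of order at most $s$ with
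\begin{equation} \label{EQ: square}
\gamma_2(Q[D];s)\leq C\log(2s)\herdisc(B).
\end{equation}
Suppose that a mechanism as in the definition of $\opt(Q,D)$ achieves error $a$. Put $k=\lfloor1/\eps\rfloor\geq1/(2\eps)$. We claim that, for every non-empty set $G$ of columns of $B$, there is a $\chi\in\{-1,0,1\}^G$ with more than $\vert G\vert/10$ non-zero entries and $\Vert B[G]\chi\Vert_\infty\leq2a/k$.

Suppose not. Draw $\xi$ uniformly from $\{0,1\}^G$ and run the mechanism on the dataset $k\xi$, which has size at most $ks\leq n$. Let $\hat\xi\in\{0,1\}^G$ be any vector for which $kB[G]\hat\xi$ is within $a$ of the released answers, chosen arbitrarily if none exists. With probability at least $9/10$ we have $\Vert B[G](\hat\xi-\xi)\Vert_\infty\leq2a/k$, and then $\hat\xi$ and $\xi$ differ in at most $\vert G\vert/10$ coordinates. The expected fraction of wrong coordinates is thus at most $0.2$.

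Changing one coordinate of $\xi$ changes $k$ records. By group privacy, the probabilities of any event under the two datasets satisfy $p\leq ep'+(e-1)\delta/\eps\leq ep'+0.02$. Each coordinate is therefore wrong with probability at least $0.98/(1+e)>0.26$, a contradiction.

Applying the claim repeatedly to the columns that have not yet received a sign, we colour any set of columns in at most $C\log(2s)$ stages. Hence $\herdisc(B)\leq C\eps a\log(2s)$, and the result follows from \eqref{EQ: square}. \qed

\subsection*{Proof of Corollary \ref{COR: stream}}

Regard the stream as a dataset on $\U\times\{1,\ldots,m\}\times\{-1,1\}$, in which $(y,t',\zeta)$ represents an update of sign $\zeta$ to $y$ in round $t'$. The larger universe changes $L$ by a constant factor. Extend each query by $q_t(y,t',\zeta)=\zeta q_t(y)$. Run the mechanism on this universe, but admit $(y,t',\zeta)$ to pool $0$ only at the start of round $t'$. Every function passed to a call vanishes on elements not yet admitted, so no future update is consulted.

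The proofs above allow admissions in any round. They show that $a_t$ estimates the sum of $q_t$ over the records admitted so far, which is $x_t(q_t)$, and they use only the columns of those records. These are columns of $Q_t[D_t]$, possibly repeated or negated, and neither operation changes $\gamma_2(\,\cdot\,;s)$. \qed

\newpage
\begin{thebibliography}{99}

\bibitem[Ailon and Chazelle(2009)]{AC}
Ailon, N. and Chazelle, B. (2009). The fast Johnson--Lindenstrauss transform and approximate nearest neighbors. \textit{SIAM Journal on Computing} 39, 302--322.

\bibitem[Bun et~al.(2017)]{BSU}
Bun, M., Steinke, T. and Ullman, J. (2017). Make up your mind: the price of online queries in differential privacy. In \textit{Proceedings of SODA}. arXiv:1604.04618.

\bibitem[Bun et~al.(2014)]{BUV}
Bun, M., Ullman, J. and Vadhan, S. (2014). Fingerprinting codes and the price of approximate differential privacy. In \textit{Proceedings of STOC}.

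\bibitem[Cesa-Bianchi et~al.(2007)]{CMS}
Cesa-Bianchi, N., Mansour, Y. and Stoltz, G. (2007). Improved second-order bounds for prediction with expert advice. \textit{Machine Learning} 66, 321--352.

\bibitem[Cohen and Lyu(2023)]{CL}
Cohen, E. and Lyu, X. (2023). The target-charging technique for privacy accounting across interactive computations. arXiv:2302.11044.

\bibitem[Dinur and Nissim(2003)]{DN}
Dinur, I. and Nissim, K. (2003). Revealing information while preserving privacy. In \textit{Proceedings of PODS}.

\bibitem[Dwork et~al.(2006)]{DMNS}
Dwork, C., McSherry, F., Nissim, K. and Smith, A. (2006). Calibrating noise to sensitivity in private data analysis. In \textit{Proceedings of TCC}.

\bibitem[Edmonds et~al.(2020)]{ENU}
Edmonds, A., Nikolov, A. and Ullman, J. (2020). The power of factorization mechanisms in local and central differential privacy. In \textit{Proceedings of STOC}.

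\bibitem[Feldman and Zrnic(2021)]{FZ}
Feldman, V. and Zrnic, T. (2021). Individual privacy accounting via a R\'enyi filter. In \textit{Advances in Neural Information Processing Systems} 34.

\bibitem[Ghazi et~al.(2025)]{PREM}
Ghazi, B. et al. (2025). PREM: privately answering statistical queries with relative error. In \textit{Proceedings of COLT}.

\bibitem[Gupta et~al.(2012)]{GRU}
Gupta, A., Roth, A. and Ullman, J. (2012). Iterative constructions and private data release. In \textit{Proceedings of TCC}.

\bibitem[Hardt and Rothblum(2010)]{HR}
Hardt, M. and Rothblum, G. N. (2010). A multiplicative weights mechanism for privacy-preserving data analysis. In \textit{Proceedings of FOCS}.

\bibitem[Kaplan et~al.(2021)]{KMS}
Kaplan, H., Mansour, Y. and Stemmer, U. (2021). The sparse vector technique, revisited. In \textit{Proceedings of COLT}. arXiv:2010.00917.

\bibitem[Li et~al.(2015)]{Li}
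Li, C., Miklau, G., Hay, M., McGregor, A. and Rastogi, V. (2015). The matrix mechanism: optimizing linear counting queries under differential privacy. \textit{The VLDB Journal} 24, 757--781.

\bibitem[Linial et~al.(2007)]{LMSS}
Linial, N., Mendelson, S., Schechtman, G. and Shraibman, A. (2007). Complexity measures of sign matrices. \textit{Combinatorica} 27, 439--463.

\bibitem[Lov\'asz et~al.(1986)]{LSV}
Lov\'asz, L., Spencer, J. and Vesztergombi, K. (1986). Discrepancy of set-systems and matrices. \textit{European Journal of Combinatorics} 7, 151--160.

\bibitem[Matou\v{s}ek(1995)]{Mat}
Matou\v{s}ek, J. (1995). Tight upper bounds for the discrepancy of half-spaces. \textit{Discrete and Computational Geometry} 13, 593--601.

\bibitem[Matou\v{s}ek et~al.(2020)]{MNT}
Matou\v{s}ek, J., Nikolov, A. and Talwar, K. (2020). Factorization norms and hereditary discrepancy. \textit{International Mathematics Research Notices} 2020, 751--780.

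\bibitem[Muthukrishnan and Nikolov(2012)]{MN}
Muthukrishnan, S. and Nikolov, A. (2012). Optimal private halfspace counting via discrepancy. In \textit{Proceedings of STOC}.

\bibitem[Nikolov(2015)]{Nik}
Nikolov, A. (2015). An improved private mechanism for small databases. In \textit{Proceedings of ICALP}. arXiv:1505.00244.

\bibitem[Nikolov et~al.(2013)]{NTZ}
Nikolov, A., Talwar, K. and Zhang, L. (2013). The geometry of differential privacy: the sparse and approximate cases. In \textit{Proceedings of STOC}. arXiv:1212.0297.

\bibitem[Nikolov and Tang(2026)]{NT}
Nikolov, A. and Tang, H. (2026). Private online release of adaptive linear queries. arXiv:2611.05602.

\bibitem[Nikolov et~al.(2026)]{NTU}
Nikolov, A., Tang, H. and Ullman, J. (2026). Online matrix factorization, online private query release, and online discrepancy minimization. In \textit{Proceedings of STOC}. arXiv:2605.08358.

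\bibitem[Roth and Roughgarden(2010)]{RR}
Roth, A. and Roughgarden, T. (2010). Interactive privacy via the median mechanism. In \textit{Proceedings of STOC}.

\end{thebibliography}

\end{document}
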